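# A Jónsson II₁ factor in ZFC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct, in ZFC, a group $G$ of cardinality $\aleph_1$ whose factor $L(G)$ has only the unavoidable nonseparable subalgebras. In particular, every proper irreducible subfactor of $L(G)$ is separable, and so is every subfactor of infinite index. In §1 and §2 we prepare a colouring and a small cancellation lemma, in §3 we build $G$, and in §4 we determine the subalgebras.

## §0 Introduction

We solve Kurosh's problem for II₁ factors. Kurosh asked for an uncountable group all of whose proper subgroups are countable, and Shelah [Sh] constructed one. In a nonseparable II₁ factor $M$, some large subalgebras cannot be avoided. If $z\ne0$ is a projection and $Q\subseteq zMz$ is a full matrix algebra with unit $z$, then $Q'\cap zMz$ is isomorphic to a corner of $M$. Call such an algebra *standard*. The problem is whether these can account for all the nonseparable subalgebras.

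Throughout, a subalgebra is a von Neumann subalgebra, and separable means separable in $\|\cdot\|_2$.

**0.1 Theorem.** *There is a group $G$ of cardinality $\aleph_1$ such that $M=L(G)$ is a nonseparable II₁ factor and:*

(a) *every subalgebra of $M$ is the direct sum of a separable algebra and at most countably many standard ones;*

(b) *every proper irreducible subfactor, and every subfactor of infinite index, is separable;*

(c) *if $\theta:M\to M^r$ is a unital normal embedding into an amplification, then $r$ is an integer and $\theta$ is unitarily conjugate to $x\mapsto x\otimes1_r$.*

I know of no printed source for this form of the problem, and of no earlier nonseparable factor with (a) or (b), even under additional axioms. Popa [Po] used malnormal subgroups to show that the factors of uncountable free groups are prime and have no Cartan subalgebra. Those factors have many nonseparable irreducible subfactors. Farah and Hirshberg [FH] obtained from $\diamondsuit$ a nonseparable hyperfinite factor with no outer automorphisms and trivial fundamental group. Separable factors with only trivial subfactors of *finite* index are due to Vaes [Va]; for factors with only trivial self-embeddings see [PV].

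The construction of $G$ by small cancellation over malnormal amalgams follows [Sh]. Letting a strong colouring choose the relators is the method of Poór and Rinot [PR]. The colouring is Todorčević's [To], which Shelah and Steprāns [SS] used for a Banach space with few operators.

For a subgroup it suffices that one useful relation holds. An element of $L(G)$ is a sum, so we must know *all* the relations among its terms and the terms of other elements, and the colouring controls only the diagonal pairs. We show in 3.3 that every relevant relation is a single relator. In 4.2 we show that the uncontrolled relators always make the same contribution, so that it can be subtracted. What remains is a nonzero map $y\mapsto\sum\xi_iy\eta_i^*$ sending all of $M$ into $L^1$ of the given subalgebra.

## §1 Finite sets and a colouring

The following is a weak form of Velleman's $\omega$-morass [Ve].

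**1.1 Claim.** *There are finite sets $F_k(\gamma)$, for $k<\omega$ and $\gamma<\omega_1$, such that:*

(a) *$F_0(\gamma)=\{\gamma\}$, and the $F_k(\gamma)$ increase with $k$ and have union $\gamma+1$;*

(b) *if $\beta\in F_k(\gamma)$ then $F_k(\beta)=F_k(\gamma)\cap(\beta+1)$;*

(c) *$F_{k+1}(\gamma)\setminus F_k(\gamma)$ is an interval of $F_{k+1}(\gamma)$, and is empty for infinitely many $k$.*

*Proof.* By induction on $\gamma$, starting with $F_k(0)=\{0\}$. For $\gamma>0$ take $\gamma_0\le\gamma_1\le\dots<\gamma$ such that every $\beta<\gamma$ is at most some $\gamma_j$. Choose $1=k_0<k_1<\dots$ so that, with $k=k_{j+1}-1$:

- $\gamma_j\in F_k(\gamma_{j+1})=F_{k+1}(\gamma_{j+1})$;
- $F_{k'}(\gamma_j)=F_{k'+1}(\gamma_j)$ for some $k'\in[k_j,k)$.

Put $F_0(\gamma)=\{\gamma\}$, and $F_k(\gamma)=F_k(\gamma_j)\cup\{\gamma\}$ for $k_j\le k<k_{j+1}$. At $k=k_{j+1}-1$ the increment is $F_k(\gamma_{j+1})\setminus(\gamma_j+1)$, an interval. The other requirements follow directly from the induction hypothesis. $\square_{1.1}$

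**1.2 Definition/Notation.** 1) For $\beta<\gamma$ let $\rho(\beta,\gamma)=\min\{k:\beta\in F_k(\gamma)\}$. Let $\mathcal Z$ consist of $\emptyset$ and all the $F_k(\gamma)$. This family is directed and closed under initial segments.

2) Fix $n=1000$. A *colour* is either the symbol $\bot$ or a tuple $(\eta,i,j_1,\dots,j_n,l,l')$, where $\eta\in2^{<\omega}$ and the other entries, its *indices*, are natural numbers.

3) Fix distinct $r_\gamma\in2^\omega$ for $\gamma<\omega_1$, and let $\Delta(\beta,\gamma)$ be the first place where $r_\beta$ and $r_\gamma$ differ. Fix a map $f$ from $\omega_1$ onto the colours with stationary fibres. For $\beta<\gamma$ put
$$c(\beta,\gamma)=f\big(\min(F_{\Delta(\beta,\gamma)}(\gamma)\setminus\beta)\big).$$

4) Suppose that to each $\delta$ in a stationary set of limit ordinals we attach a finite object, built from ordinals below $\delta$ and members of a fixed countable set. By Fodor's lemma it is constant on a stationary subset. Passing to that subset is called *stabilizing* the object.

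**1.3 Claim.** *Let $S$ be stationary. For $\delta\in S$ let $X_\delta=\{X_\delta(0)<\dots<X_\delta(d-1)\}\subseteq\omega_1\setminus\delta$, where $X_\delta\subseteq\delta'$ for $\delta<\delta'$ in $S$.*

1) *There are a stationary $S'\subseteq S$ and colours $c_{ij}$, for $i\neq j$, such that $c(X_\delta(i),X_{\delta'}(j))=c_{ij}$ for all $\delta<\delta'$ in $S'$.*

2) *For every colour $\mathbf c$ there are $\delta<\delta'$ in $S$ with $c(X_\delta(i),X_{\delta'}(i))=\mathbf c$ for all $i<d$.*

*Proof.* 1) For each $\delta$ choose $m$ such that the sequences $r_{X_\delta(i)}{\restriction}m$ are distinct. Stabilize $m$, these sequences, the sets $F_m(X_\delta(j))\cap\delta$, and the colours $f(\min(F_k(X_\delta(j))\setminus\delta))$ for $k\le m$.

For $\delta<\delta'$ and $i\ne j$, the number $k=\Delta(X_\delta(i),X_{\delta'}(j))<m$ now depends only on $i,j$. The set $F_k(X_{\delta'}(j))$ misses $[\delta,\delta')$, so the colour of the pair is the stabilized one.

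2) Take a countable elementary submodel $\mathfrak M$ of a large $H(\chi)$, containing all the data, such that $\zeta=\mathfrak M\cap\omega_1$ has $f(\zeta)=\mathbf c$. Take $\delta'>\zeta$ in $S$, and $m$ with $\zeta\in F_m(X_{\delta'}(i))$ for all $i$.

The set of $\delta\in S$ with $r_{X_\delta(i)}{\restriction}m=r_{X_{\delta'}(i)}{\restriction}m$ for all $i$ belongs to $\mathfrak M$ and contains $\delta'$. So it is uncountable, and contains some $\delta''>\delta'$. Let $m_i=\Delta(X_{\delta'}(i),X_{\delta''}(i))\ge m$, and let $m'$ exceed all the $m_i$.

By elementarity there is $\delta\in S\cap\zeta$, above all the sets $F_{m'}(X_{\delta'}(i))\cap\zeta$, with $r_{X_\delta(i)}{\restriction}m'=r_{X_{\delta''}(i)}{\restriction}m'$ for all $i$. Then $\Delta(X_\delta(i),X_{\delta'}(i))=m_i$, and the minimum in 1.2(3) is $\zeta$. $\square_{1.3}$

## §2 Small cancellation

**2.1 Notation.** A subgroup $H\le L$ is *malnormal* if $tHt^{-1}\cap H=\{1\}$ for all $t\in L\setminus H$. For such $t$, the map $(a,b)\mapsto atb^{-1}$ is one to one on $H\times H$. Malnormality is transitive.

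In $P=K*_HL$, a *reduced word* is a nonempty product of letters taken alternately from $K\setminus H$ and $L\setminus H$. Two reduced words are *equivalent* if their values lie in the same double coset of $H$. By the normal form theorem they then have the same length, and their letters satisfy $y_i=h_{i-1}x_ih_i^{-1}$ with $h_i\in H$. So corresponding segments are equivalent too.

Let $\mathcal R$ be a family of reduced words of length $2n$. A *rotation* is a cyclic permutation of $\mathbf r$ or $\mathbf r^{-1}$, for $\mathbf r\in\mathcal R$, which begins with a letter of $L$. Two rotations count as different if they differ in $\mathbf r$, in the sign, or in the starting position.

**2.2 Fact** ([LS, IV.2.8 and V.11.2]). 1) A reduced word of even length which is conjugate to $\mathbf r\in\mathcal R$ is conjugate by an element of $H$ to a cyclic permutation of $\mathbf r$.

2) Let $\mathcal R^*$ be the set of conjugates of the $\mathbf r^{\pm1}$ whose reduced form $x_1\cdots x_m$ has $x_mx_1\notin H$. A *piece* is an element $b$ such that two distinct members of $\mathcal R^*$ can be written as $bc$ and $bc'$ without cancellation (the two adjacent letters may merge, but not into $H$). Suppose that $\lambda\le1/6$, that $2n>1/\lambda$, and that all pieces have length less than $2n\lambda$. Then every nontrivial element of the normal closure of $\mathcal R$ has, in its reduced form, a segment of more than $2n(1-3\lambda)$ letters equivalent to a segment of a cyclic permutation of some $\mathbf r^{\pm1}$.

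**2.3 Claim.** *Assume that $H$ is malnormal in $L$, and that different rotations never have equivalent initial segments of length $7$. Let $\bar P$ be the quotient of $P$ by $\mathcal R$. Then:*

(a) *$K$ and $L$ embed in $\bar P$ and intersect in $H$, and no reduced word of length less than $2n$ is trivial in $\bar P$;*

(b) *a reduced word of length $2n$ which begins in $L$ and is trivial in $\bar P$ equals $hch^{-1}$ in $P$, for a rotation $c$ and some $h\in H$;*

(c) *$K$ is malnormal in $\bar P$.*

*Proof.* Pieces have length at most $9$.

[Why? Otherwise two distinct members of $\mathcal R^*$ have reduced forms with the same first nine letters. Conjugate both by the first one or two letters. We get distinct words of even length which begin in $L$ and share seven letters. By 2.2(1) they are $h_1c_1h_1^{-1}$ and $h_2c_2h_2^{-1}$ for rotations $c_1,c_2$, and by assumption $c_1=c_2$. If $t$ is the first letter of this rotation then $h_1tH=h_2tH$. So $h_1=h_2$ by malnormality, a contradiction.]

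Thus 2.2(2) applies with $\lambda=1/100$ and gives segments of more than $1940$ letters. In particular $K$ and $L$ embed.

Let $w$ be reduced, of length at most $2n$, and trivial in $\bar P$. Replace its long segment by the inverse of the rest of the relator. The result has length less than $120$ and is trivial in $\bar P$, so it is trivial in $P$. Hence $w$ is conjugate in $P$ to some $\mathbf r^{\pm1}$, and its length is $2n$. This gives (a), and with 2.2(1) it gives (b).

Suppose that (c) fails, so $uku^{-1}=k'$ in $\bar P$, where $u\notin K$ and $k,k'\in K\setminus\{1\}$. We may take $u$ to be a shortest word representing a member of its double coset of $K$. Then $u$ begins and ends in $L$. Also, no segment of $u$ of more than $n$ letters is equivalent to a segment of a cyclic permutation of any $\mathbf r^{\pm1}$.

The word $uku^{-1}$ has a reduced form $u_1zu_1^{-1}$, where $z$ is one letter. Indeed, if $k\notin H$ take $z=k$, and if $k\in H$ take $z=tkt^{-1}\notin H$, where $t$ is the last letter of $u$. Apply 2.2(2) to $u_1zu_1^{-1}k'^{-1}$. The long segment has at most $1000$ letters in each of $u_1$ and $u_1^{-1}$, so it contains $z$ and more than $900$ letters on each side of it. Take a seven-letter segment of $u_1$ near $z$ which begins in $L$. It is equivalent to an initial segment of a rotation of $\mathbf r$, and also to one of a rotation of $\mathbf r^{-1}$. This contradicts the assumption. $\square_{2.3}$

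## §3 The group

**3.1 Definition.** 1) Take generators $v_\gamma$ for $\gamma<\omega_1$. A word is *below* $\xi$ if it uses only generators $v_\beta$ with $\beta<\xi$. Let $\langle w_{\gamma,l}:l<\omega\rangle$ list the words below $\gamma+1$, with repetitions, so that $w_{\gamma,l}$ uses only generators indexed in $F_l(\gamma)$.

2) We shall declare some pairs $\beta<\gamma$ *active* and give each of them a relator. For $Z\in\mathcal Z$, let $\Gamma(Z)$ be the group with generators $v_\gamma$, $\gamma\in Z$, and with the relators of the active pairs from $Z$. Only pairs with $\rho\le k$ occur in $F_k(\gamma)$, so the following is a definition by induction on $k$.

Let $\rho(\beta,\gamma)=k+1$. If $c(\beta,\gamma)=\bot$, the pair is not active. Otherwise write $c(\beta,\gamma)=(\eta,i,j_1,\dots,j_n,l,l')$ and put
$$t=w_{\gamma,i},\quad s=w_{\beta,i},\quad p_m=w_{\gamma,j_m},\quad q=w_{\gamma,l},\quad q'=w_{\gamma,l'}.$$
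The pair is active if:

(α) $\eta\subseteq r_\gamma$, and all the indices are at most $k$;

(β) $p_1,\dots,p_n,q,q'$ are below $\beta$, and the $p_m$ are distinct in $\Gamma(F_k(\gamma))$;

(γ) $t$ does not equal a word below $\gamma$ in $\Gamma(F_k(\gamma))$, and $s$ does not equal a word below $\beta$ in $\Gamma(F_k(\beta))$.

Its relator is then
$$\mathbf r(\beta,\gamma)=t(p_1sq)\,t(p_2sq)\cdots t(p_{n-1}sq)\,t(p_nsq').$$
This uses only generators from $F_{k+1}(\gamma)$, a subset of every $Z\in\mathcal Z$ containing $\beta$ and $\gamma$.

3) Let $G$ be the group with all these generators and relators. Let $G_\xi$ be the subgroup generated by $\{v_\beta:\beta<\xi\}$. For $u\neq1$ let $\operatorname{top}(u)$ be the least $\gamma$ with $u\in G_{\gamma+1}$.

**3.2 Claim.** 1) *Each $\Gamma(Z)$ embeds in $G$, and $\Gamma(Z)\cap G_\xi=\Gamma(Z\cap\xi)$. In particular, nontrivial members of $\Gamma(Z)$ have their tops in $Z$. Each $G_\xi$ is malnormal in $G$, and $v_\xi\notin G_\xi$.*

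2) *Let $Z=F_k(\gamma)$, $Z^+=F_{k+1}(\gamma)$, $I=Z^+\setminus Z\ne\emptyset$, and $\max I<\xi\le\gamma$. Put*
$$K=\Gamma(Z^+\cap\xi),\qquad H=\Gamma(Z\cap\xi),\qquad L=\Gamma(Z).$$
*Then $\Gamma(Z^+)$ is the quotient of $K*_HL$ by the relators of the active pairs in $I\times(Z\setminus\xi)$, and the assumptions of 2.3 hold.*

3) *In (2) let $R=Z\cap\min I$. Suppose that $\sigma,\sigma'\in\Gamma(R\cup I)\setminus\Gamma(R)$ and $\sigma'=b\sigma a^{-1}$ with $a,b\in\Gamma(Z)$. Then $a,b\in\Gamma(R)$ and $\operatorname{top}(\sigma)=\operatorname{top}(\sigma')$.*

*Proof.* Let $G^\gamma$ be the group presented by the generators and active pairs below $\gamma$. We prove (1) for $G^\gamma$ and $Z\subseteq\gamma$ by induction on $\gamma\le\omega_1$, obtaining (2) and (3) on the way. Limit steps are direct limits.

Assume (1) for $G^\gamma$. By induction on $k$ we show that $\Gamma(F_k(\gamma)\cap\gamma)$ embeds malnormally in $\Gamma(F_k(\gamma))$. For $k=0$ this is $\{1\}\le\mathbb Z$. Suppose it holds for $Z=F_k(\gamma)$, and that $I\ne\emptyset$.

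*The amalgam.* The two induction hypotheses show that $H$ embeds in $K$ and embeds malnormally in $L$. A pair from $Z^+$ which lies neither in $Z^+\cap\xi$ nor in $Z$ is some $(\beta,\gamma')\in I\times(Z\setminus\xi)$. This gives the presentation in (2).

Such a pair has $\rho(\beta,\gamma')=k+1$. If it is active, then $t\in\Gamma(Z\cap(\gamma'+1))\setminus\Gamma(Z\cap\gamma')$, the element $s$ has top $\beta\notin Z$, and $p_m,q,q'\in\Gamma(Z\cap\beta)=\Gamma(R)$. The last equality holds because $I$ is an interval. So the relator is a reduced word of length $2n$. Its rotations have the form
$$(*)\qquad t^e(p_1^*s^eq_1^*)\,t^e(p_2^*s^eq_2^*)\cdots t^e(p_n^*s^eq_n^*),\qquad e=\pm1.$$
If $e=1$ then $p_1^*,p_2^*,p_3^*$ are distinct. If $e=-1$ then at least two of them equal $q^{-1}$.

*The rotations.* We first treat $\xi=\max I+1$, where $H=\Gamma(R)$ and $K=\Gamma(R\cup I)$. Once (2) is known for this $\xi$, clause (3) follows from 2.3(a), applied to $b\sigma a^{-1}\sigma'^{-1}$. We may then use (3) for the other values of $\xi$.

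Suppose that $(*)$ and a second rotation, written with bars, have equivalent initial segments of length $7$. By malnormality of $H$ in $L$, the same pair $a,b\in H$ occurs at all four letters from $L$. Thus
$$\bar t^{\,\bar e}=at^eb^{-1},\qquad \bar p_m^*\,\bar s^{\,\bar e}\,\bar q_m^*=b\,p_m^*s^eq_m^*\,a^{-1}\quad(m=1,2,3).$$
The first equation shows that the two active pairs have the same upper member. Next, $a,b\in\Gamma(R)$: this is automatic for $\xi=\max I+1$, and follows from (3) otherwise. So the pairs also have the same lower member $\beta$, and $\bar t=t$, $\bar s=s$.

By malnormality of $G_\beta$ in $G^\gamma$, the element $(\bar p_m^*)^{-1}bp_m^*$ does not depend on $m\le3$. So the three $\bar p_m^*$ are distinct exactly when the three $p_m^*$ are, which gives $\bar e=e$. Malnormality now yields $a=b=1$, and then $\bar p_m^*=p_m^*$ and $\bar q_m^*=q_m^*$. Since $p_1,\dots,p_n$ are distinct, the starting positions agree. This proves (2) and (3).

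*End of the induction.* Apply 2.3 with $\xi=\gamma$. Both $\Gamma(Z)$ and $\Gamma(Z^+\cap\gamma)$ embed in $\Gamma(Z^+)$, the second malnormally, and their intersection is $\Gamma(Z\cap\gamma)$. This continues the induction on $k$. Finally $G^{\gamma+1}$ is the direct limit of the $\Gamma(F_k(\gamma))$, and $G^\gamma$ is that of the $\Gamma(F_k(\gamma)\cap\gamma)$. So (1) holds for $G^{\gamma+1}$. $\square_{3.2}$

**3.3 Crucial Claim.** *Let $\delta\le\gamma<\omega_1$, $k_0<\omega$ and $1\le m\le n$. Assume:*

(a) *$\tau_1,\dots,\tau_m\in\Gamma(F_{k_0}(\gamma))\setminus G_\delta$ and $\sigma_1,\dots,\sigma_m\in G_\delta$;*

(b) *for $i<m$, the element $\sigma_i$ has a top $\beta_i\notin F_{k_0}(\gamma)$ and belongs to $\Gamma(F_{k_0}(\beta_i))$;*

(c) *$\tau_1\sigma_1\cdots\tau_m\sigma_m=1$.*

*Then $m=n$ and the pair $(\operatorname{top}\sigma_1,\operatorname{top}\tau_1)$ is active. Moreover, for some rotation $(*)$ of its relator there are $a_i,b_i\in G_\delta$, with $a_{n+1}=a_1$, such that*
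$$\tau_i=a_it^eb_i^{-1},\qquad\sigma_i=b_i\,p_i^*s^eq_i^*\,a_{i+1}^{-1}\qquad(1\le i\le n).$$

*Proof.* By induction on $m$. The case $m=1$ is impossible by (a).

Let $k+1=\max_{i<m}\rho(\beta_i,\gamma)$, so $k\ge k_0$. Use the notation of 3.2 with $\xi=\max\{\delta,\max I+1\}$. As $I$ is an interval which meets $\delta$, we have $Z\cap\xi=Z\cap\delta$. Hence $H\subseteq G_\delta$.

For $i<m$ call $\sigma_i$ *new* if $\beta_i\in I$. There is at least one new $\sigma_i$. The new ones belong to $\Gamma(R\cup I)\setminus H$, and the other $\sigma_i$ with $i<m$ belong to $L$. By (c), $\sigma_m\in\Gamma(Z^+)\cap G_\delta\subseteq K$.

Cut $\tau_1\sigma_1\cdots\tau_m$ at the new letters. Each part is an element of $L$ of the form $\tau_i\sigma_i\cdots\tau_j$, involving fewer than $m$ of the $\tau$'s. No part lies in $G_\delta$. [Why? Otherwise append its inverse as a last letter and apply the induction hypothesis.] So each part lies in $L\setminus H$.

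Thus (c) is a reduced word of $K*_HL$ of length at most $2m$, after absorbing $\sigma_m$ if it lies in $H$. By 2.3(a) its length is $2n$. So $m=n$, and all $\sigma_i$ with $i<n$ are new. Now 2.3(b) gives the displayed equations, with $a_i,b_i\in H$, for an active pair $(\beta,\gamma')\in I\times(Z\setminus\xi)$. Clearly $\gamma'=\operatorname{top}\tau_1$, and $\beta=\operatorname{top}\sigma_1$ by 3.2(3). $\square_{3.3}$

## §4 The factor

**4.1 Notation.** By malnormality, every $g\neq1$ in $G$ has a countable centralizer. So $M=L(G)$ is a II₁ factor of density $\aleph_1$. Write $\operatorname{tr}$ for its trace and $x=\sum\hat x(g)u_g$ for Fourier expansions. Let $E_N$ be the trace preserving expectation onto a unital subalgebra $N$, and put $E_\delta=E_{L(G_\delta)}$.

Identify $\ell^2(G)$ with $L^2(M)$. A trace class matrix $T$ on $\ell^2(G)$ can be written as $T(a,b)=\sum_i\xi_i(a)\overline{\eta_i(b)}$, with $\sum\|\xi_i\|_2^2$ and $\sum\|\eta_i\|_2^2$ finite. Define $\Phi_T:M\to L^1(M)$ by
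$$\Phi_T(y)=\sum_i\xi_iy\eta_i^*.$$
This depends only on $T$, and $\|\Phi_T(y)\|_1\le\|T\|_1\|y\|$. In terms of Fourier coefficients, $\Phi_T(u_g)=\sum T(a,b)u_{agb^{-1}}$. So malnormality gives

$(\dagger)$ if $T$ is supported on $G_\delta\times G_\delta$ and $t\notin G_\delta$, then $\|\Phi_T(u_t)\|_2$ is the Hilbert–Schmidt norm $\|T\|_2$.

In particular $\Phi_T\ne0$ when $T\neq0$.

**4.2 Main Claim.** *If $N\subseteq M$ is a nonseparable unital subalgebra, then $\Phi_T(M)\subseteq L^1(N)$ for some trace class $T\neq0$.*

*Proof.* **Stage A: the matrix $T$.** Let $D$ be the club of limit $\delta$ with $E_N(L(G_\delta))\subseteq L(G_\delta)$. For $\delta\in D$ the expectations $E_N$ and $E_\delta$ commute, so $E_\delta(N)\subseteq N$. Hence we can choose $0\ne x_\delta\in N$ with $\|x_\delta\|\le1$ and $E_\delta(x_\delta)=0$. Choose $t_\delta$ in its support, and put
$$C_\delta(a,b)=\hat x_\delta(at_\delta b^{-1})\quad\text{for }a,b\in G_\delta,$$
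with all other entries zero. By malnormality $0<\|C_\delta\|_2\le1$.

Take a stationary $S_0\subseteq D$ on which these norms are bounded away from $0$. By stabilizing finite rational approximations, find stationary sets $S_0\supseteq S_1\supseteq\cdots$ such that $\{C_\delta:\delta\in S_\nu\}$ has diameter at most $2^{-\nu}$ for $\nu\geq1$. We get $C\neq0$ with $\|C_\delta-C\|_2\le2^{-\nu}$ on $S_\nu$. Let
$$T=(CC^*)^{2n-1}C.$$
This is a nonzero trace class matrix.

Fix $g\in G$ and $\varepsilon=2^{-\nu}$. We shall show that $\Phi_T(u_g)$ is within $O(\varepsilon)$ of $N$ in $\|\cdot\|_1$, with a constant depending only on $n$. This suffices. Indeed, if $E_N(w)=0$, the normal functional $y\mapsto\operatorname{tr}(w\Phi_T(y))$ then vanishes on every $u_g$, and so on $M$.

**Stage B: finite approximations.** For $\delta\in S_\nu$, approximate $x_\delta$ using Kaplansky's theorem and subtract the image under $E_\delta$. This gives a finite sum
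$$y_\delta=\sum_{m<m_*}\lambda_mu_{\tau(\delta,m)},\qquad\|y_\delta\|\le2,\qquad\|y_\delta-x_\delta\|_2\le\varepsilon,$$
with Gaussian rational $\lambda_m$ and distinct $\tau(\delta,m)\notin G_\delta$.

Stabilize $m_*$ and the $\lambda_m$. For each $m$ and $e=\pm1$, stabilize whether $\tau(\delta,m)=at_\delta^eb^{-1}$ for some $a,b\in G_\delta$, and the unique such pair when it exists. Call the resulting stationary set $S$, and choose $\delta_*$ so that all these pairs lie in $G_{\delta_*}$. The finitely supported matrix
$$B(a,b)=\hat y_\delta(at_\delta b^{-1})\qquad(a,b\in G_\delta)$$
does not depend on $\delta\in S$, and $\|B-C\|_2\le2\varepsilon$.

Choose $\delta_*\le\delta_0<\dots<\delta_{n+1}$ in $S$ so that $t_{\delta_j}$ and the support of $y_{\delta_j}$ lie in $G_{\delta_{j+1}}$ for $j\le n$. Fix words representing
$$p_j=t_{\delta_j}^{-1}\ \ (1\le j\le n),\qquad q=t_{\delta_0}^{-1},\qquad q'=g^{-1}.$$
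Discard an initial part of $S$, so that every remaining $\delta$ exceeds $\delta_{n+1}$ and these words are below it.

**Stage C: making the pairs uniform.** Given $\delta\in S$, let $\gamma=\operatorname{top}(t_\delta)$. Choose indices such that $w_{\gamma,i}$ represents $t_\delta$, and $w_{\gamma,j_1},\dots,w_{\gamma,j_n},w_{\gamma,l},w_{\gamma,l'}$ are the words just fixed. Choose $k_0$ at least as large as these indices, and $\gamma_\delta\ge\delta$, such that $\Gamma(F_{k_0}(\gamma_\delta))$ contains $t_\delta$ and the supports of $y_\delta,y_{\delta_0},\dots,y_{\delta_n}$. Put
$$X_\delta=F_{k_0}(\gamma_\delta)\setminus\delta.$$
Choose $\eta\subseteq r_\gamma$ such that $\eta\not\subseteq r_{\gamma'}$ for every other $\gamma'\in X_\delta$.

Stabilize the colour $\mathbf c=(\eta,i,j_1,\dots,j_n,l,l')$, the numbers $k_0$ and $|X_\delta|$, and the positions in $X_\delta$ of the tops of $t_\delta$ and of each $\tau(\delta,m)$. Intersect $S$ with a club so that $X_\delta\subseteq\delta'$ for $\delta<\delta'$. Then apply 1.3(1) to get the colours $c_{ij}$.

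Let $k_1\ge k_0$ bound the indices of all the $c_{ij}$ and the lengths of their first entries. Referring to each $\gamma\in X_\delta$ by its position, stabilize:

(i) the set $F_{k_1}(\gamma_\delta)\cap\delta$ and the sequences $r_\gamma{\restriction}k_1$;

(ii) for $l\le k_1$, whether $w_{\gamma,l}\in G_\gamma$, whether this word is below $\delta$, and the word itself if it is;

(iii) for $l\le k_1$, $m<m_*$ and $e=\pm1$, whether $\tau(\delta,m)=aw_{\gamma,l}^eb^{-1}$ for some $a,b\in G_\delta$, and the unique such pair when it exists.

Choose $\alpha\in D$ above $\delta_{n+1}$ and above all the stabilized ordinals, words and group elements. In particular $g\in G_\alpha$. Discard the members of $S$ up to $\alpha$.

Let $\delta<\delta'$ be in $S$, $\beta\in X_\delta$ and $\gamma\in X_{\delta'}$. By (i), $F_{k_1}(\gamma)$ misses $[\alpha,\delta')$. So $\rho(\beta,\gamma)>k_1$, and for $l\le k_1$ the word $w_{\gamma,l}$ is below $\beta$ exactly when it is below $\delta'$. With (i), (ii) and 3.2(1) this gives:

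$(\ddagger)$ for $i\neq j$, whether $(X_\delta(i),X_{\delta'}(j))$ is active does not depend on $\delta<\delta'$. If it is active, its words $p_m,q,q'$ from 3.1 are below $\alpha$ and do not depend on $\delta,\delta'$ either.

**Stage D: the contribution off the diagonal.** For $\delta<\delta'$ in $S$ let
$$W(\delta,\delta')=\Big(\prod_{j=1}^{n-1}y_{\delta'}\,y_{\delta_j}^*\,y_\delta\,y_{\delta_0}^*\Big)\;y_{\delta'}\,y_{\delta_n}^*\,y_\delta .$$
The same product of the $x$'s lies in $N$, and $\alpha\in D$. So $E_\alpha(W(\delta,\delta'))$ is within $O(\varepsilon)$ of $N$ in $\|\cdot\|_2$.

A *term* of $W$ is a choice of $m<m_*$ for each of its $4n-1$ factors. Its scalar coefficient does not depend on $\delta,\delta'$. Its group element is
$$h=\tau_1(\pi_1^{-1}\upsilon_1\kappa_1^{-1})\cdots\tau_n(\pi_n^{-1}\upsilon_n\kappa_n^{-1}),$$
where $\tau_i,\pi_i,\upsilon_i,\kappa_i$ come from $y_{\delta'},y_{\delta_i},y_\delta,y_{\delta_0}$ respectively, except that $\kappa_n=1$. Call the term *diagonal* if the position of $\operatorname{top}\upsilon_1$ in $X_\delta$ equals that of $\operatorname{top}\tau_1$ in $X_{\delta'}$. This too does not depend on $\delta,\delta'$.

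Suppose $h\in G_\alpha$. The $i$-th bracket lies in $\Gamma(F_{k_0}(\gamma_\delta))$ and has top $\beta_i=\operatorname{top}\upsilon_i\in X_\delta$. So it lies in $\Gamma(F_{k_0}(\beta_i))$, and $\beta_i\notin F_{k_0}(\gamma_{\delta'})$. Multiply the last bracket by $h^{-1}$ and apply 3.3 with $\delta',\gamma_{\delta'},k_0$. The pair $(\operatorname{top}\upsilon_1,\operatorname{top}\tau_1)$ is active, and for a rotation of its relator we have
$$(**)\qquad\tau_i=a_it^eb_i^{-1},\qquad\upsilon_i=c_is^ed_i^{-1}.$$
Here $a_i,b_i\in G_{\delta'}$, $a_{n+1}=a_1$, and
$$c_i=\pi_ib_ip_i^*,\qquad d_i^{-1}=q_i^*a_{i+1}^{-1}\kappa_i\ \ (i<n),\qquad d_n^{-1}=q_n^*a_1^{-1}h.$$
Conversely, these equations and the relator imply that the group element of the term is $h$.

Suppose the term is not diagonal. The colour of the active pair is then one of the $c_{ij}$. By (iii), $a_i,b_i\in G_\alpha$, and so by $(\ddagger)$ also $c_i,d_i\in G_\alpha$. Thus all the equations $(**)$ are among those stabilized in (iii). They hold, with the same $a_i,b_i,c_i,d_i$, for every other pair $\bar\delta<\bar\delta'$ in $S$. By $(\ddagger)$ the corresponding relator holds there as well. So the same term of $W(\bar\delta,\bar\delta')$ has the same group element $h$.

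Hence the nondiagonal terms contribute to $E_\alpha(W(\delta,\delta'))$ an element $J$ which does not depend on $\delta,\delta'$.

**Stage E: the contribution on the diagonal.** By 1.3(2) choose a pair from $S$ whose diagonal colours are all $\bot$. No diagonal term survives $E_\alpha$, so for this pair $E_\alpha(W)=J$.

Next choose $\delta<\delta'$ whose diagonal colours are all $\mathbf c$. By the choice of $\mathbf c$, exactly one diagonal pair is active, namely $(\operatorname{top}t_\delta,\operatorname{top}t_{\delta'})$. Its relator has $t=t_{\delta'}$, $s=t_\delta$, and the $p_j,q,q'$ of Stage B.

Consider a diagonal term with $h\in G_\alpha$. By Stage B, in $(**)$ we have $a_i,b_i\in G_{\delta_*}$. Then $c_i,d_i\in G_\delta$, so by Stage B again $c_i,d_i\in G_{\delta_*}$. Therefore
$$\operatorname{top}p_i^*=\operatorname{top}\pi_i\in[\delta_i,\delta_{i+1})\qquad(1\le i\le n).$$
If $e=-1$, some $p_i^*$ would equal $t_{\delta_0}$, which is impossible. So $e=1$ and $p_i^*=p_i$: the rotation is the relator itself. The equations become
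$$\tau_i=a_it_{\delta'}b_i^{-1},\quad\pi_i=c_it_{\delta_i}b_i^{-1},\quad\upsilon_i=c_it_\delta d_i^{-1},\quad\kappa_i=a_{i+1}t_{\delta_0}d_i^{-1}\ (i<n),$$
and $h=a_1gd_n^{-1}$.

Conversely, every term of this form with $a_i,b_i,c_i,d_i\in G_{\delta_*}$ is diagonal, determines these parameters uniquely, and has group element $a_1gd_n^{-1}\in G_\alpha$. Its coefficient is
$$\prod_{i\le n}B(a_i,b_i)\overline{B(c_i,b_i)}B(c_i,d_i)\cdot\prod_{i<n}\overline{B(a_{i+1},d_i)}.$$
Summing, we get $E_\alpha(W(\delta,\delta'))=J+\Phi_{T'}(u_g)$, where $T'=(BB^*)^{2n-1}B$.

Subtract the two results. Then $\Phi_{T'}(u_g)$ is within $O(\varepsilon)$ of $N$. Since $\|T'-T\|_1=O(\varepsilon)$, the same is true of $\Phi_T(u_g)$ in $\|\cdot\|_1$. $\square_{4.2}$

**4.3 Claim.** *If $T\neq0$ and $\Phi_T(M)\subseteq L^1(N)$, then $Nz'$ is standard for some nonzero central projection $z'$ of $N$.*

*Proof.* Let $Q=N'\cap M$. Regard $\xi=(\xi_i)$ and $\eta=(\eta_i)$ from 4.1 as vectors of $L^2(M)\otimes\ell^2$. Let $P,P'$ be the projections onto the closed spans of $N\xi M$ and $N\eta M$. They commute with the right action of $M$ and the left action of $N$, so they are matrices over $Q$.

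For $w,a,b\in M$ we have $\langle w\xi a,\eta b\rangle=\operatorname{tr}(w\Phi_T(ab^*))$, which is $0$ when $E_N(w)=0$. As $\ker E_N$ is an $N$-bimodule,
$$P'(w\otimes1)P=(E_N(w)\otimes1)P'P\qquad(w\in M).$$
Since $\Phi_T\neq0$, it follows that $P'P\ne0$. Take a nonzero entry $d=(P'P)_{jk}\in Q$. Then
$$(\oplus)\qquad\sum_iP'_{ji}\,w\,P_{ik}=E_N(w)\,d\qquad(w\in M).$$
Both sequences of coefficients are square summable in $\|\cdot\|_2$. So the left side is $\Phi_U(w)$ for a trace class $U$, and $U\neq0$ because $d\ne0$.

Let $z$ be the central support of $d$ in $Q$. For $w\in Q'\cap M$, equation $(\oplus)$ says $(w-E_N(w))d=0$, so $wz=E_N(w)z$. Taking $w=z$ gives $\|E_N(z)\|_2=\|z\|_2$, so $z\in N$. Hence $(Q'\cap M)z=Nz$.

The algebra $Qz$ has a minimal projection.

[Why? Otherwise, given $\varepsilon>0$, write $z$ as a finite sum of projections $e_l\in Q$ of trace at most $\varepsilon$. Take $\delta$ so large that $U$ and the $e_l$ are supported in $G_\delta$, and take $t\notin G_\delta$. Since $E_N(u_t)z=E_N(\sum e_lu_te_l)$, two uses of $(\dagger)$ give
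$$\|U\|_2=\|E_N(u_t)d\|_2\le\Big\|\sum_le_lu_te_l\Big\|_2=\Big(\sum_l\operatorname{tr}(e_l)^2\Big)^{1/2}\le\varepsilon^{1/2}.$$
So $U=0$, a contradiction.]

Let $z'\le z$ be the central support in $Q$ of a minimal projection. Then $Qz'$ is a full matrix algebra. Also $z'\in(Q'\cap M)z\subseteq N$, so $z'$ is central in $N$, and $Nz'=(Qz')'\cap z'Mz'$. $\square_{4.3}$

**4.4 Conclusion.** *Theorem 0.1 holds.*

*Proof.* (a) We may assume that $N$ is unital. Take a maximal orthogonal family of central projections $z_j$ of $N$ with $Nz_j$ standard. It is countable; let $z$ be its sum. If $N(1-z)$ were nonseparable, 4.2 and 4.3 would give a standard direct summand of $N(1-z)\oplus\mathbb Cz$. That summand is a II₁ factor, so it lies under $1-z$. This contradicts maximality.

(b) By (a), a nonseparable subfactor is the relative commutant of a unital copy of $M_k(\mathbb C)$. Its index is $k^2$, and it is irreducible only when $k=1$.

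(c) Work in a matrix algebra over $M$ which has both $M$ and $M^r$ as corners. Take an integer $k\ge1+r$ and $k\times k$ matrix units $f_{lm}\in M$ with $\sum f_{ll}=1$. Put $p=f_{11}$. Take a projection $q\in M$ of trace $r/k$ orthogonal to $p$, and $v$ with $v^*v=\theta(p)$ and $vv^*=q$.

The factor $\{x+v\theta(x)v^*:x\in pMp\}$ is nonseparable, so by (a) it is standard. Its relative commutant in $(p+q)M(p+q)$ is therefore a full matrix algebra, in which $p$ is a minimal projection. So $r$ is an integer, and there are matrix units $(e_{ij})_{0\le i,j\le r}$ with $e_{00}=p$ and
$$v\theta(x)v^*=\sum_{i=1}^re_{i0}xe_{0i}\qquad(x\in pMp).$$
For $1\le i\le r$ put $w_i=\sum_l\theta(f_{l1})v^*e_{i0}f_{1l}$. These satisfy $w_i^*w_i=1_M$, have orthogonal ranges with sum $\theta(1)$, and satisfy $\theta(x)w_i=w_ix$ for all $x\in M$. $\square_{4.4}$

**4.5 Discussion.** 1) By 0.1(c), all automorphisms of $M$ are inner and its fundamental group is trivial.

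2) If $G'\le G$ is uncountable, then $L(G')$ is irreducible in $M$, because centralizers of nontrivial elements are countable. So $G'=G$ by 0.1(b), and we recover the existence of a Jónsson group of cardinality $\aleph_1$ from [Sh].

3) I do not know whether a nonseparable hyperfinite factor can satisfy 0.1(a).
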